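# Weyl asymptotics for the scattering resonances of ellipsoids

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper establishes a Weyl law for the resonances of obstacles with no continuous symmetry. For every ellipsoid with distinct semi-axes in odd dimension $n\ge3$, the number of Dirichlet or Neumann resonances of modulus less than $r$ is asymptotic to a positive multiple of $r^n$. The rescaled resonances have a limit distribution, which is expressed through hyperelliptic integrals. To our knowledge, the ball was the only obstacle for which such a law had been known.

## 1. Introduction

### 1.1. Resonances

Let $n\ge3$ be odd and let $\mathcal O\subset\mathbb R^n$ be a compact obstacle with smooth boundary and connected complement. Consider the Laplacian outside $\mathcal O$ with the Dirichlet or the Neumann condition. The resolvent $(-\Delta-k^2)^{-1}:L^2_{\rm comp}\to L^2_{\rm loc}$ continues meromorphically from $\operatorname{Im}k>0$ to the whole plane. Its poles $k_j$, repeated with multiplicity, are the *resonances*. They lie in the lower half-plane, and their counting function is
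$$N(r):=\#\{j:|k_j|<r\}.$$

Melrose [Me84] proved that $N(r)=O(r^n)$. Whether $N(r)/r^n$ has a positive limit, as it does for the eigenvalues of a bounded domain, is a long-standing question. Accounts of the subject can be found in [DZ19] and [Zw17].

### 1.2. Prior related results

The answer is known when the problem reduces to Bessel functions.

**Theorem 1.1** ([Zw89]; Theorem 1 in [St06]). *If $\mathcal O$ is a ball of radius $a$, then $N(r)\sim A_na^nr^n$, with an explicit constant $A_n>0$.*

We know of no other obstacle for which the asymptotics of $N(r)$ has been found. Even the order of growth is unknown in general. The available lower bound is of order $r^{n-1}$ [LP69], [Be74], and the order $r^n$ has been reached under trapping assumptions [St99]. For certain strictly convex obstacles, the resonances in cubic bands near the real axis obey a Weyl law [SZ99], [Ji15], but their number is only of order $r^{n-1}$. In even dimensions, Christiansen [Ch17] proved a lower bound of order $r^n$ on the first nonphysical sheet.

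More is known for Schrödinger operators. Weyl laws hold on the line [Zw87], for radial potentials with a jump [Zw89], and for generic or random members of suitable families [Ch12], [DV14], [Sj14], [DN17]; see [Cu26] for recent work in this direction. The genericity arguments average over a parameter, and so do not decide the question for a prescribed scatterer.

### 1.3. This paper

We consider the ellipsoid
$$\mathcal O=\Big\{x\in\mathbb R^n:\sum_{i=1}^n x_i^2/a_i^2\le1\Big\},\qquad 0<a_1<\dots<a_n,\tag{1.1}$$
and set $V:=(2\pi)^{-n}\operatorname{vol}(B^n)\operatorname{vol}(\mathcal O)$, where $B^n$ is the unit ball.

**Theorem 1.2.** *Let $n\ge3$ be odd and let $\mathcal O$ be the ellipsoid (1.1). As $R\to\infty$, the measures $R^{-n}\sum_j\delta_{k_j/R}$ converge vaguely to a measure $\mathfrak m$, which is homogeneous of degree $n$ and is the same for both boundary conditions. It gives positive mass to the open lower half-plane. In particular,*
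$$N(r)=C_{\mathcal O}\,r^n+o(r^n),\qquad C_{\mathcal O}=\frac n{2\pi}\int_{-\pi/2}^{\pi/2}h(e^{i\theta})\,d\theta-2V>0,\tag{1.2}$$
*where $h$ is the function defined in (2.9).*

**Remark 1.** By homogeneity, $\mathfrak m$ charges no circle centered at the origin and at most countably many rays. A Weyl law therefore holds in every sector whose sides avoid these rays.

**Remark 2.** For $n=3$ the theorem covers all triaxial ellipsoids. We do not treat repeated semi-axes, and we obtain no rate for the remainder.

Although the Helmholtz equation separates in ellipsoidal coordinates, two difficulties arise that are absent for the ball. First, the $n-1$ separation constants depend on the frequency. At complex frequencies they form the joint spectrum of non-selfadjoint operators, whose distribution has to be found. Second, the scattering determinant is a product of factors $1+x$, and one must prove that cancellations in these factors do not lower its growth.

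The first difficulty is resolved by reducing the spectral conditions to three-term relations between Wronskians. For the second, we show that the loss of growth is a nonnegative superharmonic function in a half-plane, which vanishes too fast at the origin to be nonzero.

Several of the tools are borrowed. Wronskians of recessive solutions, arranged along a triangulation by WKB curves, come from [Si75] and [GMN13]. Lemma 4.2 is Riemann's bilinear relation, written in the form of Penner's formula [Pe92]. Lemma 5.2 uses the standard argument by which positive currents are excluded from totally real sets, cf. [Ba94]. Subharmonic limits of rescaled determinants appear in [Ch12], [DV14] and [DN17]. Quadratic differentials were applied to the related Heine–Stieltjes problem in [MR11].

### 1.4. Frequent notations

- We write $g:=n-1$, $b_i:=-a_i^2$, $A(z):=\prod_{i=1}^n(z-b_i)$ and $\mathbb H:=\{\operatorname{Re}\kappa>0\}$. The frequency is $k=i\kappa$.
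- To a point $p=(\kappa,\tau)\in\mathbb H\times\mathbb C^g$ we attach
$$P(z):=\kappa^2z^g+\tau_1z^{g-1}+\dots+\tau_g,\qquad Q(z):=\frac{P(z)}{4A(z)}.$$
The dilation $Rp:=(R\kappa,R^2\tau)$ multiplies $P$ by $R^2$.
- A dot stands for $d/d\xi:=2\sqrt A\,d/dz$. Thus $\mathcal DE:=4AE''+2A'E'=\ddot E$.
- Area measure is denoted by $dm$, the current of integration over a curve $\Gamma$ by $[\Gamma]$, and $dd^c:=\frac i\pi\partial\bar\partial$. The facts we use about currents are collected in the appendix of [DS10].
- The letter $C$ denotes positive constants whose values may vary.

Section 2 reduces Theorem 1.2 to three statements, which are proved in Sections 3–5. The proofs of three lemmas are deferred to the appendices.

## 2. Proof of Theorem 1.2

The proof has three steps.

1. The scattering determinant is written as a product over the points of an analytic curve.
2. The dilates of this curve are shown to converge to an explicit current.
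3. The growth of the product is shown to be the one that this current predicts.

### 2.1. The scattering determinant

For $Y\in L^2(\mathbb S^g)$, let $\mathbf F(k)Y$ be the coefficient of $|x|^{-g/2}e^{ik|x|}$ in the wave scattered from $\int e^{ikx\cdot\theta}Y(\theta)\,d\theta$. The scattering matrix and its determinant are
$$S(k)=\mathrm{Id}+(ik/2\pi)^{g/2}\mathbf F(k),\qquad s(k):=\det S(k).$$
We use the following facts; see [St06, §§2–3 and Theorem 5] and, for (S2), also [Me88] and [Ch98].

**(S1)** The function $s$ is holomorphic for $\operatorname{Im}k\ge0$. Its zeros there are the points $\bar k_j$, with multiplicities, and $\log|s(k)|\le C(1+|k|^n)$.

**(S2)** On the real line $s=e^{2\pi i\sigma}$, where $\sigma$ is real, odd, and $\sigma(r)=-Vr^n+o(r^n)$ as $r\to\infty$.

**(S3)** $\displaystyle\int_0^r\frac{N(t)}t\,dt=2\int_0^r\frac{\sigma(t)}t\,dt+\frac1{2\pi}\int_0^\pi\log|s(re^{i\theta})|\,d\theta$.

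Since $N\ge0$, they imply
$$\int_0^\pi\big|\log|s(re^{i\theta})|\big|\,d\theta\le C(1+r^n).\tag{2.1}$$

### 2.2. The product formula

Consider the ellipsoidal wave equation
$$\mathcal DE=PE.\tag{2.2}$$
For $\varepsilon\in\{0,1\}^n$, let $\Gamma^\varepsilon$ be the set of $p\in\mathbb H\times\mathbb C^g$ for which (2.2) has a nonzero solution $\prod_i(z-b_i)^{\varepsilon_i/2}F(z)$ with $F$ entire. Let $\mathcal N$ be the set of $p$ such that
$$\frac{P(z)}{A(z)}=\kappa^2\sum_i\frac{t_i}{z-b_i}+\sum_{i<j}\frac{r_{ij}}{(z-b_i)(z-b_j)}\tag{2.3}$$
for some $t_i,r_{ij}\ge0$ with $\sum t_i=1$. This set is closed and invariant under dilations.

On $\mathcal N$, the polynomial $P$ takes no values in $(-\infty,0]$ for $z\ge0$. Hence
$$\Psi(p):=-2\int_0^\infty\Big(\sqrt{Q(z)}-\frac\kappa{2\sqrt z}\Big)dz,\tag{2.4}$$
with the principal root, is holomorphic near $\mathcal N$ and satisfies $\Psi(Rp)=R\Psi(p)$.

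**Theorem 2.1.**

*(i) Each $\Gamma^\varepsilon$ is an analytic curve contained in $\mathcal N$. Its fibre $\Gamma^\varepsilon_\kappa$ over $\kappa$, counted with the multiplicities of the projection, satisfies*
$$\#\{\tau\in\Gamma^\varepsilon_\kappa:|\tau|\le\Lambda\}\le C(1+|\kappa|^2+\Lambda)^{g/2}.\tag{2.5}$$

*(ii) There are functions $x_\varepsilon$, holomorphic near $\mathcal N$, with the following properties. For each $\delta>0$, if $|\arg\kappa|\le\frac\pi2-\delta$ and $|\kappa|$ is large enough, then*
$$s(i\kappa)=\prod_\varepsilon\prod_{\tau\in\Gamma^\varepsilon_\kappa}\big(1+x_\varepsilon(\kappa,\tau)\big),\tag{2.6}$$
*and, uniformly over such points of $\mathcal N$,*
$$|x_\varepsilon|=e^{\operatorname{Re}\Psi}\big(1+O(|\kappa|^{-1})\big),\qquad \operatorname{Re}\Psi\le C|\kappa|-C^{-1}|\tau|^{1/2}.\tag{2.7}$$

### 2.3. The limit of the spectral curve

Let $\mathcal Z$ be the hypersurface on which $PA$ has a multiple root, and fix $p_0\notin\mathcal Z$. Choose $\vartheta\in(-\frac\pi2,\frac\pi2)$ so that, at $p_0$, none of the trajectories
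$$\operatorname{Im}\Big(e^{-i\vartheta}\int\sqrt Q\,dz\Big)=\text{const}$$
has both ends at roots of $PA$. This excludes only countably many $\vartheta$.

The structure of the trajectories is then as follows, see [Str84] and [BS15, §3]. Three of them leave each zero of $P$, and one leaves each $b_i$. We call these *rays*. All rays tend to $\infty$ in a common direction. They divide the plane into one half-plane and finitely many strips, with exactly one root of $PA$ on each boundary line.

Near the common direction, fix the branch of $\sqrt z$ with $\operatorname{Re}(\kappa\sqrt z)>0$. For a ray $\gamma$ starting at a root $a$, set
$$t_\gamma:=\lim_{z\to\infty}\Big(\int_a^z\sqrt Q\,dz-\kappa\sqrt z\Big),$$
where $\sqrt Q\sim\kappa/(2\sqrt z)$ at the end of $\gamma$. This is half of a period of $\sqrt Q\,dz$ on the curve $y^2=PA$, which has genus $g$. It extends holomorphically to a small ball $U$ around $p_0$.

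Let $t_{j1},t_{j2},t_{j3}$ correspond to the rays at the $j$-th zero of $P$, numbered counterclockwise, and put
$$\alpha_j:=t_{j3}-t_{j1},\qquad\beta_j:=t_{j3}-t_{j2},\qquad j=1,\dots,g.$$
We call $U$, together with these functions, a *chart*. A *selection* is a vector $\zeta=(\zeta_1,\dots,\zeta_g)$ with $\zeta_j\in\{\alpha_j,\beta_j,\alpha_j-\beta_j\}$. By Lemma 4.2 below, $(\kappa,\zeta)$ are local coordinates for every selection.

Let $\Sigma_U$ be the set of $p\in U$ at which, for each $j$, the maximum of $0,\operatorname{Re}\alpha_j,\operatorname{Re}\beta_j$ is attained at least twice. Such a point is *simple* if each maximum is attained exactly twice. Near a simple point, $\Sigma_U=\{\operatorname{Re}\zeta=0\}$ for a unique selection $\zeta$.

Finally, let $\Gamma_R$ be the disjoint union over $\varepsilon$ of the curves $\{p:Rp\in\Gamma^\varepsilon\}$, and set $T_R:=R^{-g}[\Gamma_R]$.

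**Theorem 2.2.** *As $R\to\infty$, the currents $T_R$ converge to a closed positive current $T$, which gives no mass to any local complex hypersurface. In each chart, the limit points of $\Gamma_R$ belong to $\Sigma_U$, and $T$ is carried by the simple points. Near a simple point,*
$$T=\frac2{\pi^g}\int_{\mathbb R^g}[\zeta=it]\,dt.\tag{2.8}$$

Thus the slice of $T$ over $\kappa$ is the measure
$$\nu_\kappa=2\pi^{-g}\,|d\operatorname{Im}\zeta_1\wedge\dots\wedge d\operatorname{Im}\zeta_g|$$
on the simple points of the fibre. Define
$$h(\kappa):=\int\max\big(\operatorname{Re}\Psi(\kappa,\tau),0\big)\,d\nu_\kappa(\tau).\tag{2.9}$$
This function is nonnegative and homogeneous of degree $n$. By (2.5) and (2.7), it belongs to $L^\infty_{\rm loc}(\mathbb H)$.

### 2.4. Asymptotic analysis

**Theorem 2.3.** *As $R\to\infty$, the functions $u_R(\kappa):=R^{-n}\log|s(iR\kappa)|$ converge to $h$ in $L^1$ on every bounded subset of $\mathbb H$.*

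Let us deduce Theorem 1.2. By (S1), (S2), Green's formula and the Cauchy–Riemann equations, for $\varphi\in C_c^\infty(\mathbb C)$,
$$\frac1{R^n}\sum_j\varphi(\bar k_j/R)=\frac1{2\pi}\int_{\operatorname{Im}k>0}u_R(-ik)\,\Delta\varphi(k)\,dm-\int_{\mathbb R}\frac{\sigma(Rx)}{R^n}\,\partial_x\varphi(x)\,dx.$$
By Theorem 2.3 and (S2), the right-hand side converges to
$$\frac1{2\pi}\int_{\operatorname{Im}k>0}h(-ik)\,\Delta\varphi(k)\,dm-nV\int_{\mathbb R}\varphi(x)x^{n-1}dx.\tag{2.10}$$
Being a limit of positive measures, (2.10) is a positive measure, and the convergence is vague. Its reflection in the real axis is $\mathfrak m$. Homogeneity is evident, and radial test functions give the value of $C_{\mathcal O}$ in (1.2).

Suppose that $\mathfrak m$ does not charge the open half-plane. Then $h$ is harmonic, so that $h(e^{i\theta})$ is a linear combination of $\cos n\theta$ and $\sin n\theta$. Since $h\ge0$ and $n>1$, this forces $h=0$. But then (2.10) is a nonzero negative measure, a contradiction. ∎

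## 3. Proof of Theorem 2.1

### 3.1. Separation of variables

For $z>b_1$ and $\omega\in\mathbb S^g$, let $X(z,\omega):=(\sqrt{z-b_i}\,\omega_i)_{i=1}^n$. The surface $z=0$ is $\partial\mathcal O$. The roots $z_j\in(b_{j+1},b_j)$ of $\sum_i\omega_i^2/(t-b_i)$ are coordinates on each orthant of the sphere, and $z,z_1,\dots,z_g$ are the ellipsoidal coordinates of $X$, which are orthogonal.

With $L_{ij}:=\omega_i\partial_j-\omega_j\partial_i$, define operators $\mathbf H_1,\dots,\mathbf H_g$ on $\mathbb S^g$ by
$$\mathbf P(z):=A(z)\Big(\kappa^2\sum_i\frac{\omega_i^2}{z-b_i}-\sum_{i<j}\frac{L_{ij}^2}{(z-b_i)(z-b_j)}\Big)=\kappa^2z^g+\sum_{j=1}^g\mathbf H_jz^{g-j}.\tag{3.1}$$
The classical separation of variables [Ar64], [Ka86] states that these operators commute, that
$$\mathbf P(z)=\kappa^2\prod_j(z-z_j)+\sum_j\prod_{l\ne j}\frac{z-z_l}{z_j-z_l}\,\mathcal D_{z_j},\tag{3.2}$$
and that the equation $\Delta u=\kappa^2u$ takes the form $\mathcal D_zu=\mathbf P(z)u$.

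Let $Y$ be a smooth joint eigenfunction, $\mathbf H_jY=\tau_jY$, of parity $\varepsilon_i$ in each $\omega_i$. By (3.2), it solves (2.2) in each variable $z_j$. Parity prescribes the exponent $\varepsilon_i/2$ at each endpoint $b_i$. Hence
$$Y=\omega^\varepsilon\prod_jF(z_j),$$
where $F$ is regular at all the $b_i$, so entire, and is unique up to a constant. Conversely, this formula defines a smooth joint eigenfunction whenever $p\in\Gamma^\varepsilon$, because the symmetric polynomials in $z_1,\dots,z_g$ are polynomials in $\omega$. Thus $\Gamma^\varepsilon$ is the joint spectrum in the parity class $\varepsilon$, and the joint eigenspaces are one-dimensional.

### 3.2. Proof of (i)

Pairing (3.1) with a normalized eigenfunction gives (2.3), with $t_i=\|\omega_iY\|^2$ and $r_{ij}=\|L_{ij}Y\|^2$. Hence $\Gamma^\varepsilon\subset\mathcal N$.

We have $\mathbf H_1=-\Delta_{\mathbb S^g}+\kappa^2W$ with $W$ bounded. For $M=C(1+|\kappa|^2+\Lambda)$, the $l$-th singular value of $(\mathbf H_1+M)^{-1}$ is at most $Cl^{-2/g}$. By Weyl's inequality, the modulus of its $l$-th eigenvalue obeys the same bound. Distinct joint eigenvalues have linearly independent eigenfunctions, so (2.5) holds without multiplicities.

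The set $\Gamma^\varepsilon$ is defined by $g$ holomorphic equations, namely the vanishing of the Wronskians of the Frobenius solutions at consecutive $b_i$. Its fibres are discrete, so it is a curve on which the projection to $\kappa$ is locally a finite branched covering. Passing to nearby unramified fibres gives (2.5) with multiplicities.

### 3.3. Proof of (ii)

Let $K$ be the solution of (2.2) with $K\sim z^{-g/4}e^{-\kappa\sqrt z}$ as $z\to+\infty$. Let $I$ be the solution with exponent $\varepsilon_1/2$ at $b_1$, normalized by $I\sim z^{-g/4}e^{\kappa\sqrt z}$. Define
$$x_\varepsilon:=-(-1)^{g/2+|\varepsilon|}\,\frac{I(0)}{K(0)},$$
with $\dot I(0)/\dot K(0)$ in place of $I(0)/K(0)$ in the Neumann case.

**Lemma 3.1.** *The function $x_\varepsilon$ is well defined and holomorphic near $\mathcal N$, and satisfies (2.7).*

*Proof.* See Appendix A. ∎

Let $\kappa>0$. Then the joint eigenfunctions form an orthogonal basis of $L^2(\mathbb S^g)$. We claim that the operator with the symmetric kernel $e^{-\kappa X(z,\omega)\cdot\theta}$ commutes with every $\mathbf P(w)$.

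To see this, apply $\mathbf P(w)/A(w)$ to the kernel in the variable $\omega$, using
$$L_{ij}^2e^{v\cdot\omega}=\big((\omega_iv_j-\omega_jv_i)^2-\omega_iv_i-\omega_jv_j\big)e^{v\cdot\omega},\qquad v_i=-\kappa\sqrt{z-b_i}\,\theta_i.$$
The terms containing $\omega_iv_i$ are symmetric in $(\omega,\theta)$. The remaining ones add up to $\kappa^2$ times
$$\sum_i\frac{\omega_i^2}{w-b_i}-\sum_{i\ne j}\frac{(z-b_j)\,\omega_i^2\theta_j^2}{(w-b_i)(w-b_j)}=\sum_i\frac{\omega_i^2\theta_i^2}{w-b_i}-(z-w)\sum_{i\ne j}\frac{\omega_i^2\theta_j^2}{(w-b_i)(w-b_j)},$$
which is symmetric too. This proves the claim.

Consequently, for a joint eigenfunction $Y$, the incident wave $\int e^{-\kappa X\cdot\theta}Y(\theta)\,d\theta$ equals $f(z)Y(\omega)$. Here $f$ solves (2.2) and has exponent $\varepsilon_1/2$ at $b_1$. Since $|X|=\sqrt z+O(z^{-1/2})$, Laplace's method gives
$$f=(-1)^{|\varepsilon|}(2\pi/\kappa)^{g/2}I.$$
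The scattered wave is the multiple of $K(z)Y(\omega)$ determined by the boundary condition at $z=0$. Hence $S(i\kappa)Y=(1+x_\varepsilon)Y$.

This proves (2.6) for large positive $\kappa$ outside the countable set of branch values. By (2.5) and (2.7), the product converges locally uniformly in the stated region and is holomorphic there. So (2.6) holds throughout the region. ∎

## 4. Proof of Theorem 2.2

We use the Liouville–Green theorem [Ol74, Ch. 6, §11] in the following form. Suppose that $\operatorname{Re}\int\sqrt Q\,dz$ increases along a path avoiding the roots of $PA$, and that
$$\mathcal V:=\int\big|P^{-1/4}\,\mathcal D(P^{-1/4})\big|\,|d\xi|+\sup|\dot P||P|^{-3/2}$$
is small. Then (2.2) has solutions
$$E_\pm=P^{-1/4}e^{\pm\int\sqrt Q\,dz}\big(1+O(\mathcal V)\big),\qquad\dot E_\pm=\pm\sqrt P\,E_\pm\big(1+O(\mathcal V)\big).\tag{4.1}$$
On an infinite path, the error in each solution tends to zero at the end where that solution is recessive.

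### 4.1. The three-term relations

**Lemma 4.1.** *Fix $\varepsilon$ and a sufficiently small chart $U$. For large $R$ there are holomorphic functions $\alpha_{j,R}\to\alpha_j$ and $\beta_{j,R}\to\beta_j$, converging uniformly on $U$, such that $Rp\in\Gamma^\varepsilon$ if and only if*
$$1+e^{R\alpha_{j,R}(p)}+e^{R\beta_{j,R}(p)}=0,\qquad j=1,\dots,g.\tag{4.2}$$

*Proof.* Cut the plane along the $n$ rays that leave the points $b_i$. The resulting domain $G$ is simply connected. The solutions of (2.2) in $G$ form a two-dimensional space, on which the Wronskian $[f,\tilde f]:=2\sqrt A(f\tilde f'-f'\tilde f)$ is constant.

Near infinity, the cuts divide a sector around their common direction into $n+1$ consecutive gaps. For the parameter $Rp$, let $f_l$, $l=0,\dots,n$, be the solution in $G$ that is asymptotic to $z^{-g/4}e^{-R\kappa\sqrt z}$ in the $l$-th gap.

Consider a strip, or the half-plane, with its ends in the gaps $l$ and $l'$. Let $\gamma,\gamma'$ be the rays forming one of its boundary lines, and choose an interior trajectory. Along it, $P/P|_{p_0}$ is uniformly close to $1$ for $p\in U$, so $\operatorname{Re}\int\sqrt Q\,dz$ remains monotone. Also $\mathcal V=O(1/R)$, since the integrand is $O(R^{-1}|z|^{-3/2})|dz|$ at infinity.

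By (4.1), the exponential factors of $f_l$ and $f_{l'}$ are $\exp R(t_\gamma-\int_a^z\sqrt Q)$ and $\exp R(t_{\gamma'}+\int_a^z\sqrt Q)$, where $a$ is the common endpoint of the two rays. Therefore, uniformly on $U$,
$$R^{-1}\log\big|[f_l,f_{l'}]\big|\to\operatorname{Re}(t_\gamma+t_{\gamma'}).\tag{4.3}$$
In particular, $f_l$ and $f_{l'}$ are independent. This applies to $f_{l-1}$ and $f_l$, because the two banks of the $l$-th cut form a boundary line of a strip.

Continuation across the $l$-th cut is the monodromy around its endpoint $b_i$. It is an involution and it takes $f_{l-1}$ to $f_l$. Hence the solution with exponent $\varepsilon_i/2$ at $b_i$ is $f_{l-1}+(-1)^{\varepsilon_i}f_l$. After changing the signs of the $f_l$ successively, we may assume that this solution is $f_l-f_{l-1}$ for every $l$.

Now $Rp\in\Gamma^\varepsilon$ if and only if all these differences are proportional. Equivalently, *the points $f_0,\dots,f_n$ lie on an affine line in the space of solutions.*

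The three rays at a zero of $P$ single out three of these points. Two zeros on opposite sides of a strip share two distinct points. Since $G$ is connected, any two zeros are linked by a chain of such strips. Every $f_l$ occurs in some triple, because the strip adjacent to a cut has a zero of $P$ on its other side. (Otherwise its closure would be the whole plane.) Thus all the points are collinear if and only if each of the $g$ triples is.

A triple $f^1,f^2,f^3$ is collinear if and only if
$$[f^1,f^2]+[f^2,f^3]+[f^3,f^1]=0.$$
Divide by the first term and write the other two as $e^{R\alpha_{j,R}}$ and $e^{R\beta_{j,R}}$. By (4.3), the real parts of $\alpha_{j,R},\beta_{j,R}$ converge to those of $\alpha_j,\beta_j$. With suitable branches of the logarithm and a smaller $U$, the functions themselves converge. ∎

**Lemma 4.2.** *In a sufficiently small chart, the following hold for each fixed $\kappa$.*

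*(a) The map $\tau\mapsto(\operatorname{Re}\alpha_j,\operatorname{Re}\beta_j)_{j=1}^g\in\mathbb R^{2g}$ is a local diffeomorphism.*

*(b) For every selection $\zeta$, the map $\tau\mapsto\zeta$ is locally biholomorphic.*

*Proof.* See Appendix B. ∎

### 4.2. The limit at simple points

Equation (4.2) has no solutions where one of its terms dominates exponentially. Hence the limit points of $\Gamma_R$ in $U$ lie in $\Sigma_U$.

Near a simple point, one term of each equation is exponentially smaller than the other two and can be absorbed into one of them. The system becomes $e^{R\zeta_{j,R}}=-1$, $j=1,\dots,g$, with $\zeta_{j,R}\to\zeta_j$. By Lemma 4.2(b), its solutions are discs indexed by a lattice of mesh $2\pi/R$. Summing over the $2^n$ parities shows that $T_R$ converges near this point to the current (2.8).

Let $T_U$ be the current on $U$ that is carried by the simple points and is given there by (2.8). We claim that
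$$T_U=2^n\bigwedge_{j=1}^gdd^c\max(0,\operatorname{Re}\alpha_j,\operatorname{Re}\beta_j),\tag{4.4}$$
where the product is the limit obtained by mollifying the convex function $\max(0,x,y)$.

Indeed, the Hessian of this function consists of constant multiples of arc length on three half-lines. By Lemma 4.2(a), the arguments of the $g$ factors, together with $\kappa$, are real coordinates. So the limit exists, gives no mass to the nonsimple points, and equals (2.8) at the simple ones. In particular, $T_U$ is closed.

By Lemma 4.2(a), the nonsimple points of $\Sigma_U$ in each fibre lie on finitely many submanifolds of real dimension less than $g$. The slices of $T_U$ are absolutely continuous on $g$-dimensional submanifolds. It follows that the currents $T_U$ agree on overlaps, and define a closed positive current $T^0$ off $\mathcal Z$.

Moreover, $T^0$ charges no complex hypersurface. In all but countably many fibres, a hypersurface cuts out a proper analytic set, which is a null subset of $\{\operatorname{Re}\zeta=0\}$.

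### 4.3. No mass remains elsewhere

Call a linear form $\ell(\tau)$ *admissible* if it is a positive multiple of $\tau_1+\sum_{j\ge2}\delta_j\tau_j$ with sufficiently small real $\delta_j$. By (2.3), on $\mathcal N$,
$$\operatorname{Re}\ell\ge C^{-1}|\tau|-C|\kappa|^2,\qquad|\operatorname{Im}\ell|\le C|\kappa|^2.\tag{4.5}$$
For $0\le\chi\in C_c^\infty(\mathbb H)$, Stokes' theorem on the sheets of $\Gamma_R$ gives
$$\int\chi\,dd^c|e^{-\ell}|^2\wedge T_R=\int|e^{-\ell}|^2\,dd^c\chi\wedge T_R.\tag{4.6}$$

The right-hand side is bounded, by (2.5). Since $dd^c|e^{-\ell}|^2=\frac i\pi|e^{-\ell}|^2d\ell\wedge d\bar\ell$ and the admissible forms span the dual space, we obtain a mass bound. Namely, over compact subsets of $\mathbb H$, the mass of $e^{-\delta|\tau|}T_R$ is bounded for every $\delta>0$. This justifies the integrations by parts below.

Let $T$ be the limit of $T_R$ along a subsequence. Then $T^0\le T$. By the Skoda–El Mir theorem, a closed positive current of locally finite mass off an analytic set remains closed when extended by zero. Hence $T':=T-T^0$ is closed and positive on $\mathbb H\times\mathbb C^g$. It remains to prove that $T'=0$.

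The support $\mathcal E$ of $T'$ consists of points of $\mathcal Z$ and nonsimple points. So each fibre $\mathcal E_\kappa$ meets $\mathbb R^g$ in a Lebesgue null set. By (2.5), the slices $\tilde\nu_\kappa$ of $T$ and $\nu'_\kappa$ of $T'$ are defined for almost every $\kappa$, and have polynomial growth, locally uniformly in $\kappa$.

The functions
$$Z_R(\kappa):=R^{-g}\sum_{(\kappa,\tau)\in\Gamma_R}e^{-\ell(\tau)}$$
are holomorphic and locally bounded. Along the subsequence they converge locally uniformly to a function $Z$, which equals $\int e^{-\ell}d\tilde\nu_\kappa$ almost everywhere.

For $\kappa_0>0$, the number $R^gZ_R(\kappa_0)$ is the trace of $\exp(-R^{-2}\ell(\mathbf H))$ at frequency $R\kappa_0$. The operator $R^{-2}\ell(\mathbf H)$ is selfadjoint and semiclassically elliptic. The leading term of the heat trace asymptotics gives
$$Z(\kappa_0)=\int e^{-\ell}\,d\lambda,$$
where $\lambda$ is the image of $(2\pi)^{-g}$ times Liouville measure on $T^*\mathbb S^g$ under the joint symbol.

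By (3.2), the joint symbol $\tau$ is determined by $P(z_j)=-4A(z_j)\eta_j^2$, where $\eta_j$ is the momentum dual to $z_j$. For fixed distinct $z_j$, the map $\eta\mapsto\tau$ is a local diffeomorphism wherever all $\eta_j\ne0$. Hence $\lambda$ is absolutely continuous on $\mathbb R^g$, and $\lambda(\mathcal E_{\kappa_0})=0$.

Let $\kappa\to\kappa_0$ through a set of full measure. Any limit of $\tilde\nu_\kappa$ is supported in the fibre of $\mathcal N$ over $\kappa_0$, which is real. It has the same Laplace transform as $\lambda$ on an open set, so it equals $\lambda$. Since $\mathcal E$ is closed,
$$\limsup_{\kappa\to\kappa_0}\Big|\int e^{-\ell}d\nu'_\kappa\Big|\le\int_{\mathcal E_{\kappa_0}}e^{-\ell}d\lambda=0.$$

Testing $dT'=0$ against $\chi e^{-\ell}d\kappa$ shows that $\int e^{-\ell}d\nu'_\kappa$ agrees almost everywhere with a holomorphic function. This function vanishes on the positive axis, hence identically.

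Replace $\ell$ by a small positive multiple. Then (4.5) gives $\operatorname{Re}e^{-\ell}>0$ on $\mathcal N$ over any prescribed compact set. So $\nu'_\kappa=0$ for almost every $\kappa$, that is, $T'\wedge d\kappa\wedge d\bar\kappa=0$. Identity (4.6) for $T'$ now gives $T'\wedge d\ell\wedge d\bar\ell=0$ for all admissible $\ell$.

Therefore $T'=0$. Every subsequential limit equals $T^0$, which proves the theorem. ∎

## 5. Proof of Theorem 2.3

### 5.1. The defect current

The functions $u_R$ are subharmonic and locally bounded above. By (2.1), every sequence $R\to\infty$ has a subsequence along which $u_R\to u$ in $L^1_{\rm loc}(\mathbb H)$, and
$$\int_{\mathbb H\cap\{|\kappa|<r\}}|u|\,dm\le Cr^{n+2},\qquad r>0.\tag{5.1}$$
We will show that $u=h$.

On the part of $\Gamma_R$ of parity $\varepsilon$, define the subharmonic functions
$$v_R:=R^{-1}\log|1+x_\varepsilon(Rp)|,\qquad w_R:=R^{-1}\log\big(1+|x_\varepsilon(Rp)|\big),$$
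and set $v:=\max(\operatorname{Re}\Psi,0)$. Then $v_R\le w_R$, and (2.6) says that $u_R(\kappa)$ is $R^{-g}$ times the sum of $v_R$ over the fibre. Estimates (2.5) and (2.7) have three consequences.

- We have $w_R-v\to0$ uniformly on compact sets.
- We have $w_R-v_R\to0$ uniformly on compact sets that avoid $\{\operatorname{Re}\Psi=0\}$.
- Over a compact subset of $\mathbb H$, there is a $\Lambda$ such that $\operatorname{Re}\Psi<-1$ on $\mathcal N\cap\{|\tau|\ge\Lambda\}$. The points with $|\tau|\ge\Lambda$ contribute $o(1)$ to the fibre sums of $|v_R|$ and $w_R$.

Consider the positive currents $\Theta_R:=(w_R-v_R)T_R$. For $\chi\in C_c^\infty(\mathbb H)$,
$$\int\chi\,\Theta_R\wedge dm(\kappa)\to\int\chi\,(h-u)\,dm.\tag{5.2}$$

To bound their full mass, take
$$\varphi:=\chi(\kappa)^2\chi_1(\tau)(1+|\tau|^2),$$
where $\chi$ is real and $\chi_1\ge0$ is a cutoff equal to $1$ for $|\tau|\le\Lambda+1$. Since $v_R$ is subharmonic,
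$$\int\Theta_R\wedge dd^c\varphi\le\int w_RT_R\wedge dd^c\varphi\le C.$$
For $|\tau|\le\Lambda+1$, the Cauchy–Schwarz inequality gives
$$dd^c\varphi\ge\tfrac12\chi^2dd^c|\tau|^2-C\mathbf 1_{\operatorname{supp}\chi}\,dd^c|\kappa|^2.$$
On the rest of $\operatorname{supp}\varphi$, the mass of $\Theta_R$ tends to zero. Together with (5.2), these estimates show that $\Theta_R$ has locally bounded mass.

Pass to a further subsequence along which $\Theta_R\to\Theta\ge0$. The support of $\Theta$ is proper over $\mathbb H$. It lies in $\{\operatorname{Re}\Psi=0\}$ and, in each chart, in $\Sigma_U$. By (5.2), the push-forward of $\Theta$ to $\mathbb H$ is $h-u$. Finally,
$$dd^c\Theta=dd^cv\wedge T-\mu,\qquad\mu:=\lim dd^c(v_RT_R)\ge0.\tag{5.3}$$
In particular, $dd^c\Theta$ is a measure.

### 5.2. The support of the defect

Let $U$ be a small chart centered at a point of $\mathcal N\setminus\mathcal Z$. For a selection $\zeta$, put
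$$J_\zeta:=\det\frac{\partial(\Psi,\zeta_1,\dots,\zeta_g)}{\partial(\kappa,\tau_1,\dots,\tau_g)}.$$

**Lemma 5.1.** *None of the functions $J_\zeta$ vanishes identically.*

*Proof.* See Appendix C. ∎

**Lemma 5.2.** *In $U$, the support of $\Theta$ is contained in the zero set of $\prod_\zeta J_\zeta$.*

*Proof.* Suppose not. Among the points of the support at which all $J_\zeta\ne0$, choose a point $p$ that maximizes the number of indices $j$ with $(\operatorname{Re}\alpha_j,\operatorname{Re}\beta_j)\ne(0,0)$.

At nearby points of the support, these pairs stay on the same half-lines as at $p$. By maximality, the other pairs stay at the origin. Hence, for some selection $\zeta$, the function
$$\rho:=(\operatorname{Re}\Psi)^2+\sum_j(\operatorname{Re}\zeta_j)^2$$
vanishes on the support near $p$, and so does $d\rho$.

Let $\chi\ge0$ be a cutoff supported near $p$. Both $\Theta$ and $dd^c\Theta$ have measure coefficients, so
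$$\int\chi\,\Theta\wedge dd^c\rho=\int\Theta\wedge dd^c(\chi\rho)=\int\chi\rho\,dd^c\Theta=0.$$
Since $J_\zeta(p)\ne0$, the form $dd^c\rho$ is strictly positive near $p$. Thus $\Theta=0$ near $p$, a contradiction. ∎

### 5.3. The defect vanishes

By Lemmas 5.1 and 5.2, the support of $\Theta$ is covered by $\mathcal Z$ and countably many local hypersurfaces $\{f=0\}$. We claim that $dd^cv\wedge T$ charges none of them.

By Theorem 2.2, $T$ does not charge $\{f=0\}$. Hence there is a convex increasing function $\Phi$, with $\Phi(-\infty)=-\infty$, such that $\Phi(\log|f|)$ is locally integrable for the mass measure of $T$. The Chern–Levine–Nirenberg inequality [DS10] states that a plurisubharmonic function with this property is also locally integrable for $dd^cv\wedge T$, whenever $v$ is locally bounded and plurisubharmonic. The claim follows.

The measure $dd^c\Theta$ is carried by the support of $\Theta$. So (5.3) gives $dd^c\Theta\le0$. Pushing forward, we conclude that *$h-u$ is a nonnegative superharmonic function on $\mathbb H$.*

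Suppose that it is not identically zero. By comparison with a Green function of $\mathbb H$, it is then at least $C^{-1}\operatorname{Re}\kappa$ near the origin. Its mean over the disc $|\kappa-r|<r/2$ is therefore at least $C^{-1}r$ for small $r$. On the other hand, (5.1) and the homogeneity of $h$ bound this mean by $Cr^n$. Since $n>1$, this is impossible. Hence $u=h$, and $u_R\to h$ in $L^1_{\rm loc}(\mathbb H)$ along the whole family.

It remains to control $u_R$ near the imaginary axis. On a half-disc $\mathbb H\cap\{|\kappa|<2r\}$, the functions $C-u_R$ are nonnegative, superharmonic and bounded in $L^1$. Map the half-disc conformally onto the unit disc. The map extends conformally across the open diameter, and circular means of superharmonic functions decrease with the radius. Therefore the integral of $|u_R|$ over $\{|\kappa|<r,\ 0<\operatorname{Re}\kappa<\delta\}$ is $O(\delta)$, uniformly in $R$. This completes the proof. ∎

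## Appendix A. Proof of Lemma 3.1

Let $p\in\mathcal N$, and let $\mathcal C$ be the convex cone generated by $1$ and $\kappa^2$. Its aperture is less than $\pi$. By (2.3), $P(z)\in\mathcal C\setminus\{0\}$ for $z>b_1$.

Integrate the identity
$$\frac d{d\xi}(\dot E\bar E)=|\dot E|^2+P|E|^2.$$
For the solution with exponent $\varepsilon_1/2$ at $b_1$, integration from $b_1$ gives $\dot E\bar E\in\mathcal C\setminus\{0\}$. Integration from infinity gives $-\dot K\bar K\in\mathcal C\setminus\{0\}$. Thus the two solutions are independent, and $K(0)\dot K(0)\ne0$. The normalization of $I$ is equivalent to
$$K\dot I-\dot KI=2\kappa.\tag{A.1}$$
So $x_\varepsilon$ is well defined and holomorphic near $\mathcal N$.

Now let $|\arg\kappa|\le\frac\pi2-\delta$. By (2.3), $P$ is a combination, with coefficients in $\mathcal C$, of fixed polynomials that are positive on $[b_1/2,\infty)$. On this half-line, therefore,
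$$|P^{(j)}|\le C(1+|z|)^{-j}|P|,\qquad|P|\ge C^{-1}|\kappa|^2(1+|z|)^g,\qquad\operatorname{Re}\sqrt Q\ge C^{-1}|\sqrt Q|.$$
These bounds give $\mathcal V\le C/|\kappa|$, uniformly in $\tau$. By (4.1), up to factors $1+O(1/|\kappa|)$,
$$K(0)=\kappa^{1/2}P(0)^{-1/4}e^{-\Psi/2},\qquad\dot K(0)=-\sqrt{P(0)}\,K(0).$$

At $z=b_1/2$, both $\dot I/I$ and $\sqrt P$ belong to $\mathcal C$, so
$$|\dot I/I+\sqrt P|\ge C^{-1}\big(|\dot I/I|+|\sqrt P|\big).$$
Expand $I$ in the basis (4.1), normalized at this point. The coefficient of $E_+$ is then at least a fixed fraction of that of $E_-$. Since $\operatorname{Re}\int_{b_1/2}^0\sqrt Q\,dz\ge C^{-1}|\kappa|$, it follows that
$$\dot I(0)=\sqrt{P(0)}\,I(0)\big(1+O(1/|\kappa|)\big).$$
Substitution into (A.1) shows that both $I(0)/K(0)$ and $-\dot I(0)/\dot K(0)$ equal $e^\Psi(1+O(1/|\kappa|))$. This is the first estimate in (2.7).

For the second, write $Q=\kappa^2q_1+q_2$ according to (2.3), and put $\varrho:=\sum r_{ij}$. We have
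$$\int_0^\infty\Big|\sqrt{q_1}-\frac1{2\sqrt z}\Big|dz\le C,\qquad\sqrt Q-\kappa\sqrt{q_1}=\frac{q_2}{\sqrt Q+\kappa\sqrt{q_1}}.$$
The last denominator has argument at most $\frac\pi2-\delta$ in absolute value. So the real part of the fraction is nonnegative, and on $[0,1]$ it is at least
$$C^{-1}\frac{\varrho}{\sqrt\varrho+|\kappa|}\ge C^{-1}(\sqrt\varrho-|\kappa|).$$
Since $|\tau|\le C(\varrho+|\kappa|^2)$, the second estimate follows. ∎

## Appendix B. Proof of Lemma 4.2

It suffices to work at the center of the chart. A nonzero variation $\delta\tau$ changes $\sqrt Q\,dz$ by
$$\phi(z)\,dz=\frac{\delta P(z)}{4\sqrt{PA}}\,dz,\qquad\deg\delta P\le g-1.$$
This differential is integrable along every ray, $|\phi|^2$ is integrable in the plane, and $\delta t_\gamma=\int_\gamma\phi\,dz$. We prove that
$$\sum_j\operatorname{Im}\big(\overline{\delta\alpha_j}\,\delta\beta_j\big)=-2\int_{\mathbb C}|\phi|^2dm<0.\tag{B.1}$$

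In each strip, and in the half-plane, choose a primitive $f$ of $\phi$ whose values at the two ends are $\pm d/2$. The integral of $|\phi|^2$ over this region is $\frac12\operatorname{Im}\oint\bar f\,df$.

On a boundary ray $\gamma$ we have $f=\pm(d/2+f_\gamma)$. Here $f_\gamma$ is the primitive that vanishes at infinity, for the branch used to define $t_\gamma$. Thus
$$\bar f\,df=(\bar d/2+\bar f_\gamma)\,df_\gamma.$$
Each ray is traversed twice, in opposite directions, so the terms $\bar f_\gamma df_\gamma$ cancel in the sum over all regions.

Consider a boundary line formed by the rays $\gamma,\gamma'$, with the region lying counterclockwise from $\gamma$ to $\gamma'$. Then $d=\delta t_\gamma+\delta t_{\gamma'}$, and the line contributes
$$\tfrac14\operatorname{Im}\big(\bar d\,(\delta t_\gamma-\delta t_{\gamma'})\big)=\tfrac12\operatorname{Im}\big(\overline{\delta t_{\gamma'}}\,\delta t_\gamma\big).$$
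At a point $b_i$ the two rays coincide and the contribution is zero. The three contributions at the $j$-th zero of $P$ add up to $-\frac12\operatorname{Im}(\overline{\delta\alpha_j}\delta\beta_j)$. This proves (B.1).

If all $\delta\alpha_j,\delta\beta_j$ were imaginary, or if $\delta\zeta=0$ for some selection, then every term on the left of (B.1) would vanish. Hence the maps in (a) and (b) have injective differentials. ∎

## Appendix C. Proof of Lemma 5.1

Suppose that $J_\zeta\equiv0$ in $U$. By Lemma 4.2(b), this means that $d\Psi$ lies in the span of $d\zeta_1,\dots,d\zeta_g$. The functions $\zeta_j$ continue analytically along all paths that avoid $\mathcal Z$. The function $\Psi$ continues along those that also avoid $\{P(0)=0\}$.

For a simple arc $\gamma$ from $0$ to a root of $PA$, avoiding the other roots, put $I_\gamma:=\int_\gamma\sqrt Q\,dz$. First let $\gamma$ end at a zero $a$ of $P$. Splitting the integral (2.4) at $a$ gives
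$$\Psi=-2I_\gamma+(\text{a period}).$$

Keeping $\kappa$ and the other zeros fixed, move $a$ along $\gamma$ to a point near $0$, once around $0$, and back. This loop is contractible in the complement of $\mathcal Z$, so the periods and $\zeta$ return to their values. When $a$ is near $0$, the integral $I_\gamma$ is $a^{3/2}$ times a holomorphic function, so it changes sign. Thus $\Psi$ continues to $\Psi+4I_\gamma$. It follows that $dI_\gamma$ lies in the span of the $d\zeta_j$.

Next let $\gamma$ end at some $b_i$. Extend it to a zero of $P$ in two ways, passing on either side of $b_i$. The square root has opposite signs on the two extensions, so the two integrals add up to $2I_\gamma$. Hence $dI_\gamma$ lies in the same span in this case too.

Choose disjoint arcs from $0$ to all $2g+1$ roots of $PA$. The differences of the corresponding $I_\gamma$ generate the periods of $\sqrt Q\,dz$ over $\mathbb Q$.

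Now take a nonzero tangent vector $\delta p\in\mathbb C^{g+1}$ with $\delta\zeta=0$. Then all periods of
$$\frac{\delta P(z)}{\sqrt{PA}}\,dz,\qquad\delta P\ne0,\quad\deg\delta P\le g,$$
vanish. This differential has at most a double pole, at the single point over $z=\infty$. Its primitive is therefore a nonconstant meromorphic function with at most one simple pole. No such function exists on a compact Riemann surface of genus $g\ge1$. ∎
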